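# Full strong exceptional collections on classical flag varieties, and tilting bundles on all flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a full strong exceptional collection of equivariant vector bundles on every symplectic and orthogonal Grassmannian in characteristic zero, and hence on every $G/P$ with $G$ classical. We also prove that every $G/P$, of any type and in any characteristic, carries an equivariant tilting bundle.

## 1. Introduction

It is conjectured that every rational homogeneous variety $G/P$ in characteristic zero has a full exceptional collection of vector bundles [KP, Conjecture 1.1]. One also expects a *strong* full exceptional collection, that is, one with no higher Ext groups between its members [Bö].

### Previous results

* Kapranov [Ka] constructed full strong exceptional collections of bundles in type A and on quadrics.
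* Kuznetsov and Polishchuk [KP] constructed exceptional collections of maximal length in types B, C and D, and conjectured that they are full.
* Fonarev [F] proved fullness for Lagrangian Grassmannians. Guseva and Novikov [GN] proved that the collections of [KP] on all symplectic Grassmannians are full and consist of bundles.
* In types B and D, full collections of bundles were known for quadrics, for Grassmannians of isotropic planes [Ku, KS], and in small cases such as the spinor varieties of dimensions 10 and 15 [MR, BFS].
* Samokhin and van der Kallen [SvdK] constructed a full exceptional collection on every $G/P$ over $\mathbb Z$. Its objects are defined as complexes, and their theorem does not assert that they are bundles or that the collection is strong.
* Tilting bundles in arbitrary characteristic were constructed on ordinary Grassmannians in [BLV, E].

### New results

Throughout, $G$ is a simply connected semisimple group over an algebraically closed field $\Bbbk$, and $P$ is a reduced parabolic subgroup.

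**Theorem A.** *Suppose that $\operatorname{char}\Bbbk=0$ and that all simple factors of $G$ have type A, B, C or D. Then $D^b(G/P)$ has a full strong exceptional collection of $G$-equivariant vector bundles.*

The collection on isotropic Grassmannians is explicit (Theorem 2.2). To my knowledge, the existence of a full exceptional collection of bundles is new for general orthogonal Grassmannians and spinor varieties. Strongness is new already for general Lagrangian Grassmannians. The proof does not use [F], [GN] or [SvdK].

**Theorem B.** *For any $G$ and any characteristic, there is a $G$-equivariant vector bundle $\mathcal T$ on $G/P$ that classically generates $D^b(G/P)$ and satisfies*
$$\operatorname{Ext}^{>0}(\mathcal T,\mathcal T\otimes\mathcal L)=0$$
*for every globally generated line bundle $\mathcal L$. In particular, $\mathcal T$ is a tilting bundle.*

In Theorem B, I do not claim that the summands of $\mathcal T$ are exceptional. Thus the conjecture on exceptional collections of bundles is not settled here for the exceptional groups.

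### Method and credit

The bundles of Theorem A are built from isotypic components of a family of Clifford modules over a space of bilinear forms. Strongness follows from the Peskine–Szpiro acyclicity lemma on that space. Fullness follows by studying supports in the same space.

The indexing set is that of [KP], and the bundles generalize Kapranov's Clifford bundles on quadrics. Testing fullness on smaller Grassmannians is an idea from [Ku]. Theorem B applies Ringel's construction of tilting modules [R] to the theory of $B$-modules of van der Kallen, Polo and Mathieu. The relevance of that theory to $D^b(G/P)$ was shown in [SvdK].

## 2. The collection

In §§2–6 the characteristic is zero.

### Notation

Let $V$ be an $N$-dimensional space with a nondegenerate form satisfying $(v,w)=\varepsilon(w,v)$, where $\varepsilon=\pm1$. In §§2–5, $G$ is $\mathrm{Spin}(V)$ or $\mathrm{Sp}(V)$, of rank $n=\lfloor N/2\rfloor$.

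Let $X$ be the Grassmannian of isotropic $k$-planes, $1\le k\le n$. If $\varepsilon=1$ we assume $2k<N$. This loses nothing, since $\mathrm{OGr}_+(n,2n)\cong\mathrm{OGr}(n-1,2n-1)$. Let $U$ be the tautological bundle and put
$$Q=V/U=(U^\perp)^*,\qquad S=U^\perp/U,\qquad \mathcal O(1)=\det U^*=\det Q.$$

We write $\Sigma^\mu$ for Schur functors, $\mu^T$ for the transposed partition, and $\Lambda$ for the full exterior algebra. Let $Y_{h,w}$ be the set of partitions with at most $h$ rows and at most $w$ columns. It is empty if $h<0$. An object is *acyclic* if all its cohomology vanishes.

In standard coordinates, the half-sum of positive roots is
$$\rho_i=c-i,\qquad c=(N+1-\varepsilon)/2 .$$

Let $\tau\in\mathbb Z$ if $\varepsilon=-1$, and $\tau\in\frac12\mathbb Z$ if $\varepsilon=1$. Let $\beta\in(\tau+\mathbb Z)^{n-k}$ be dominant for $\mathrm{Sp}(S)$ or $\mathrm{Spin}(S)$. We denote by $S^\beta(\tau)$ the irreducible equivariant bundle of highest weight $(\tau,\dots,\tau;\beta)$. Thus $\Sigma^aU^*\otimes S^\beta(\tau)$ has highest weight $(a_1+\tau,\dots,a_k+\tau;\beta)$.

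Put $\|\beta\|=\max|\beta_j|$, with $\|\beta\|=0$ if $k=n$. For an integer $p\ge0$, even if $\varepsilon=-1$, and for $\tau\in\frac p2+\mathbb Z$, set
$$\mathbb S_p(\tau)=\bigoplus_{\|\beta\|\le p/2}S^\beta(\tau).$$
Then $\mathbb S_p(\tau)^*\cong\mathbb S_p(-\tau)$. Every irreducible summand of $\mathbb S_p(\tau)\otimes\mathbb S_{p'}(\tau')$ is a summand of $\mathbb S_{p+p'}(\tau+\tau')$.

We use two standard consequences of Schur complexes [W, §2.4].

**(R1)** The bundle $\Sigma^\kappa Q$ has a resolution whose term in degree $-i$ is the sum of $\Sigma^{\kappa/\delta^T}V\otimes\Sigma^\delta U$ over $\delta\subseteq\kappa^T$ with $|\delta|=i$.

**(R2)** The bundles $\Sigma^\mu U^\perp$ with $\mu_1\le m$ generate the same triangulated category as the bundles $\Sigma^\alpha U^*$ with $\alpha$ having at most $m$ rows. The former are the Schur summands of $\Lambda(U^\perp\otimes\Bbbk^m)$.

### Clifford bundles

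Let $M$ be a vector space of dimension $t$, and let $Z$ be the space of $\varepsilon$-symmetric bilinear forms $\sigma$ on $M$. Its coordinate ring $R$ is $\operatorname{Sym}(\operatorname{Sym}^2M)$ or $\operatorname{Sym}(\Lambda^2M)$. Put
$$d(m)=m(m+\varepsilon)/2 .$$
Then $\dim Z=d(t)$. The forms of corank $m$, if there are any, form one $\mathrm{GL}(M)$-orbit of codimension $d(m)$.

The space $V\otimes M$ carries the symmetric form $(\ ,\ )\otimes\sigma$. Let $\mathrm{Cl}$ be the corresponding sheaf of Clifford algebras on $X\times Z$, and define
$$\mathbb E=\mathrm{Cl}\,/\,\mathrm{Cl}\cdot(U\otimes M).$$
This is a $G\times\mathrm{GL}(M)$-equivariant vector bundle. Its Clifford filtration has associated graded $\Lambda(Q\otimes M)\otimes R$.

Regard $\mathbb E$ as a quasi-coherent sheaf on $X$. For a partition $\mu$ with $\mu_1\le t$, put
$$E_t^\mu=\operatorname{Hom}_{\mathrm{GL}(M)}(\Sigma^{\mu^T}M,\mathbb E),\qquad F_t^\mu=(E_t^\mu)^*.$$
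These are $G$-equivariant bundles of finite rank. The Cauchy formula and the Littlewood–Richardson rule give:

**(R3)** The bundle $E_t^\mu$ is filtered by one copy of $\Sigma^\mu Q$ and by copies of $\Sigma^\kappa Q$ with $\kappa\subsetneq\mu$.

**Lemma 2.1.** *If $\sigma$ has rank $r$, then $\mathbb E_\sigma=\mathbb E|_{X\times\{\sigma\}}$ is a direct sum of the bundles*
$$\Lambda(Q\otimes\Bbbk^{t-r})\otimes S^\beta(r/2),\qquad\|\beta\|\le r/2,$$
*each occurring with positive multiplicity.*

*Proof.* Splitting off $\ker\sigma$ splits off the tensor factor $\Lambda(Q\otimes\ker\sigma)$. So assume $r=t>0$.

The action of $G$ on $V\otimes M$ lifts to a map $G\to\mathrm{Spin}(V\otimes M)\subset\mathrm{Cl}_\sigma^\times$. The action $x\mapsto xg^{-1}$ on $\mathrm{Cl}_\sigma$ gives a second equivariant structure on $\mathbb E_\sigma$. For this action $\mathrm{Cl}_\sigma$ is a sum of spinor modules, and its character is a positive multiple of $\prod_{i=1}^n(z_i^{1/2}+z_i^{-1/2})^r$.

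At the base point of $X$, the algebra $\mathrm{Cl}_\sigma$ is free over $\Lambda(U\otimes M)$, whose character is $\prod_{i\le k}(1+z_i^{-1})^r$. So the character of the fibre of $\mathbb E_\sigma$ is a positive multiple of
$$(z_1\cdots z_k)^{r/2}\prod_{j>k}(z_j^{1/2}+z_j^{-1/2})^r .$$
All weights have the same first $k$ coordinates, so the unipotent radical of the stabilizer acts trivially. Every constituent is therefore some $S^\beta(r/2)$ with $\|\beta\|\le r/2$.

It remains to see that all such $\beta$ occur. If $\varepsilon=-1$, the last product is the character of $(\Lambda S)^{\otimes r/2}$, and $\beta$ is a sum of at most $r/2$ fundamental weights.

If $\varepsilon=1$, the product is the character of the $r$-th tensor power of the full spinor module. Move each nonzero coordinate of $\beta$ by $\frac12$ towards $0$, and replace each zero coordinate by $\frac12$. The result $\beta'$ is dominant, $\|\beta'\|\le(r-1)/2$, and $\beta-\beta'$ is a spinor weight. Induction on $r$ and the tensor product rule for minuscule representations finish the proof. ∎

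### The blocks

Let $\tau\in[0,k]$, with $\tau\in\mathbb Z$ if $\varepsilon=-1$ and $\tau\in\frac12\mathbb Z$ if $\varepsilon=1$. Put
$$t=\lfloor\tau\rfloor,\qquad h(t)=N-k-t-1-\varepsilon .$$
Let $p(\tau)$ be the element of $\{k-t,\,k-t-1\}$ congruent to $2\tau$ modulo $2$. It is nonnegative. Define
$$\mathcal B_\tau=\{\,F_t^\mu\otimes S^\beta(\tau)\ :\ \mu\in Y_{h(t),t},\ \ \|\beta\|\le p(\tau)/2\,\}.$$

**Theorem 2.2.** *Order the union of the $\mathcal B_\tau$ by increasing $\tau$, and for fixed $\tau$ by decreasing $|\mu|$, breaking ties arbitrarily. The result is a full strong exceptional collection on $X$.*

For example, on $\mathrm{LGr}(n,2n)$ the collection consists of the $2^n$ bundles $F_t^\mu(t)$ with $0\le t\le n$ and $\mu\in Y_{n-t,t}$.

*Remark.* By (R3) and the dual of (R1), the block $\mathcal B_\tau$ generates the same category as the irreducible bundles $\Sigma^\alpha U^*\otimes S^\beta(\tau)$ with $\alpha\in Y_{t,h(t)}$ and $\|\beta\|\le p(\tau)/2$. These are the weights of the blocks of [KP, §9], with the blocks of twist at least $k$ merged into one. So Theorem 2.2 also gives fullness of those collections.

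The following observation will be used twice.

**Lemma 2.3.** *Let $C\ne0$ be a $\mathrm{GL}(M)$-equivariant bounded coherent complex on $Z$, supported at $0$. Let $H$ be its lowest nonzero cohomology module. Then the cohomology of the derived fibre of $C$ at $0$ contains the nonzero representation $\operatorname{soc}_R(H)\otimes(\det M)^{t+\varepsilon}$.*

*Proof.* Suppose $H$ is in degree $i$. The cohomology of the derived fibre in degree $i-d(t)$ is $\operatorname{Tor}^R_{d(t)}(H,\Bbbk)$. By the Koszul resolution, this is $\operatorname{soc}(H)\otimes\det Z^*$. Finally, $\det Z^*=(\det M)^{t+\varepsilon}$. ∎

## 3. Two computations with Bott's theorem

Recall that an irreducible bundle of highest weight $\lambda$ is acyclic unless $\lambda+\rho$ is regular. In the regular case its cohomology lies in a single degree. That degree is the number of *inversions*, meaning positive roots that pair negatively with $\lambda+\rho$.

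**Lemma 3.1.** *Let $\kappa$ have at most $h(t)$ rows, and let $m\ge0$ be an integer. Suppose*
$$s<0,\qquad t+s>m-1,\qquad\|\gamma\|<k-m .$$
*Then $\Sigma^\kappa Q\otimes\Lambda(U^\perp\otimes\Bbbk^m)\otimes S^\gamma(s)$ is acyclic.*

*Proof.* By (R1) and (R2), it suffices to treat $\Sigma^aU^*\otimes S^\gamma(s)$, where $\Sigma^aU^*\subset\Sigma^\delta U\otimes\Sigma^\alpha U^*$, $\delta_1\le h(t)$, and $\alpha$ has at most $m$ rows.

Then $-h(t)\le a_i\le0$ for $m<i\le k$. The corresponding coordinates of $\lambda+\rho$ lie between $t+s+2-c$ and $s+c-m-1$. The last $n-k$ coordinates have absolute value at most $\|\gamma\|+c-k-1$.

So all coordinates except the first $m$ have absolute value less than $c-m-1=\rho_{m+1}$. A regular weight has at least $m+1$ coordinates of absolute value at least $\rho_{m+1}$. Hence $\lambda+\rho$ is singular. ∎

**Lemma 3.2.** *Let $\delta$ be a partition with at most $k$ rows. Suppose $\|\gamma\|\le k-u$ and $H^\ell(X,\Sigma^\delta U\otimes S^\gamma(-u))\ne0$.*

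*(a) We have $\ell\le|\delta|+d(m)$ for every integer $m\ge\max(u,0)$.*

*(b) If $u=t$ is an integer in $[0,k]$, then $\delta$ contains the rectangle with $t$ rows of length $h(t)+1$. If $\delta$ equals this rectangle, then $\gamma=0$ and the cohomology is one-dimensional.*

*Proof.* Put $T=c-1-u$. Since $u\le k$, we have $T\ge-\frac12$. The regular weight $\lambda+\rho=(x_1,\dots,x_k;y_1,\dots,y_{n-k})$ has coordinates in $T+\mathbb Z$, and
$$x_i=T+1-i-\delta_{k+1-i},\qquad|y_l|\le T .$$

Call $z\in T+\mathbb Z$ a *hole* if $z\le T$ and $z$ is not one of the $x_i$. There are exactly $\delta_{k+1-j}$ holes above $x_j$. Therefore
$$|\delta|=\#\{(x_j,z): z\text{ is a hole and }z>x_j\}.$$

Let $J=\{j:x_j<-T\}$ and $e=|J|$. Call a point of $(T+\mathbb Z)\cap[-T,T]$ *free* if it is not plus or minus a coordinate. Free points are holes. Their number is
$$f=2T+1-2(n-e)+\zeta,$$
where $\zeta=1$ if some coordinate is zero, which is possible only in type D, and $\zeta=0$ otherwise.

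Put $\eta=1$ in types B and C, and $\eta=\zeta$ in type D. Since $2T+1=N-\varepsilon-2u$, in all three types
$$f-\eta=2(e-u)-\tfrac{1+\varepsilon}2 .\tag{1}$$
We have $f-\eta\ge-1$. In type C we have $f-\eta\ge0$, because $0$ is free. Hence $e\ge u$ in all types.

We now assign pairs $(x_j,z)$ to inversions.

* To an inversion $x_j<\pm y_l$ with $y_l\ne0$, assign $(x_j,\pm y_l)$.
* If $y_l=0>x_j$, there are two such inversions. Assign $(x_j,0)$ to one of them.
* To an inversion $x_i+x_j<0$ with $i<j$, $i\notin J$ and $x_i\ne0$, assign $(x_j,-x_i)$.

There remain the $\binom e2$ inversions $x_i+x_j<0$ with $i,j\in J$, and exactly $\eta$ further inversions for each negative $x_j$. In types B and C the latter is the inversion $x_j<0$ itself. In type D it involves the zero coordinate. If $j\notin J$, assign $(x_j,-x_j)$ to it.

By regularity, the assigned pairs are distinct, and their second entries are holes that are not free. At most $\binom e2+\eta e$ inversions are unassigned. The $ef$ pairs $(x_j,z)$ with $j\in J$ and $z$ free are unused. By (1),
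$$\ell\le|\delta|-ef+\binom e2+\eta e=|\delta|+d(e)-2e(e-u).$$

If $e\le m$, part (a) follows from $e\ge u$. If $e>m$, it follows from
$$d(e)-d(m)=\tfrac12(e-m)(e+m+\varepsilon)\le e(e-m)\le2e(e-u).$$

For (b) with $t\ge1$, the inequality $e\ge t$ gives $x_{k+1-t}\le-T-1$. This says $\delta_t\ge2T+1-k+t=h(t)+1$. For $t=0$ the rectangle is empty.

If $\delta$ is the rectangle, the numbers $|x_i|$ are $\rho_1,\dots,\rho_k$ in some order. Since $|y_l|\le\rho_1$, regularity forces $y_l=\rho_{k+l}$. So $\gamma=0$ and $\lambda+\rho$ is conjugate to $\rho$. ∎

Combining part (a) with (R1) gives, for every partition $\nu$ and every integer $m\ge\max(u,0)$,
$$H^j(X,\Sigma^\nu Q\otimes S^\gamma(-u))=0\quad\text{if }\ \|\gamma\|\le k-u\ \text{ and }\ j>d(m).\tag{2}$$

## 4. The collection is strong and exceptional

Fix $B=F_t^\mu\otimes S^\beta(\tau)\in\mathcal B_\tau$. Fix a second index $\tau'$ and a summand $S^{\beta'}(\tau')$ of $\mathbb S_{p(\tau')}(\tau')$. Write $t'=\lfloor\tau'\rfloor$, $p=p(\tau)$, $p'=p(\tau')$, and
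$$A=B^*\otimes S^{\beta'}(\tau').$$

Take $\dim M=t'$ and consider the $\mathrm{GL}(M)$-equivariant perfect complex
$$C=R\mathrm{pr}_{Z*}(\mathbb E\otimes A^*\otimes\omega_X)[\dim X].$$
Serre duality gives
$$H^{-j}(C)=\bigoplus_{\mu'_1\le t'}\operatorname{Ext}^j\big(B,\,F_{t'}^{\mu'}\otimes S^{\beta'}(\tau')\big)^*\otimes\Sigma^{\mu'^T}M .\tag{3}$$
By base change, the derived fibre of $C$ at $\sigma$ is $C_\sigma=R\Gamma(X,\mathbb E_\sigma^*\otimes A)^*$.

**Lemma 4.1.** *Let $\sigma$ have rank $r$ and corank $m=t'-r$. Put $s=\tau'-\tau-r/2$. If $s<0$, then $C_\sigma=0$. If $s\ge0$, then $C_\sigma$ has cohomology only in degrees $[-d(m),0]$.*

*Proof.* By Lemma 2.1 and (R3), the bundle $\mathbb E_\sigma^*\otimes A$ is filtered by bundles
$$\Sigma^\kappa Q\otimes\Lambda(U^\perp\otimes\Bbbk^m)\otimes S^\gamma(s),\qquad\kappa\subseteq\mu,\quad\|\gamma\|\le\tfrac12(p+p'+r).\tag{4}$$
Recall that $p+p'\le2k-t-t'$.

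*Case $s<0$.* We check the hypotheses of Lemma 3.1. First,
$$t+s-m=(\tau'-t')-(\tau-t)+r/2\ge-\tfrac12 .$$
Second, $\|\gamma\|<k-m$ will follow from $p+p'<2k-2t'+r$. This is clear if $t'-t<r$. Otherwise
$$r/2>\tau'-\tau\ge t'-t-\tfrac12\ge r-\tfrac12 .$$
This forces $r=0$, $t'=t$ and $\tau=\tau'+\frac12$. Then $p$ and $p'$ have different parities, so $p+p'<2(k-t)$, as required.

*Case $s\ge0$.* We have $\Lambda(U^\perp\otimes\Bbbk^m)\cong\Lambda(Q\otimes\Bbbk^m)(-m)$. So (4) is a sum of bundles $\Sigma^\nu Q\otimes S^\gamma(-u)$ with $u=m-s\le m$.

The condition $\|\gamma\|\le k-u$ in (2) follows from
$$\tfrac12(t+t')\ge\tau-(\tau'-t').$$
To check this, note that $\tau'\ge\tau$. If $t'=t$, the right side is at most $t$. If $t'>t$, the left side is at least $t+\frac12\ge\tau$. So (2) applies. ∎

**Semiorthogonality of the blocks.** If $\tau'<\tau$, all fibres of $C$ vanish. Hence $C=0$, and all Ext groups in (3) vanish.

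**Vanishing of higher Ext groups.** We use the acyclicity lemma [PS, I.1.8] in the following form. Over a regular local ring of dimension $q$, a complex of finite free modules in degrees $[-q,0]$ whose negative cohomology has finite length has no negative cohomology.

Suppose that $\bigoplus_{j>0}H^{-j}(C)\ne0$. Let $Z'$ be an irreducible component of its support. A general point of $Z'$ has corank $m$ with $d(m)\le\operatorname{codim}Z'$. By Lemma 4.1, near this point $C$ is represented by a free complex in degrees $[-d(m),0]$.

Localizing at the generic point of $Z'$ contradicts the acyclicity lemma. By (3), there are no higher Ext groups between members of the collection.

**Homomorphisms inside a block.** Let $\tau'=\tau$ and $h=h(t)$. By Lemma 4.1, $C$ is supported at $0$. Thus $C=H$ is a finite length $R$-module in cohomological degree $0$. We grade everything by polynomial degree in $M$.

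The degree $a$ part of the fibre $C_0$ is dual to the cohomology of
$$\Lambda^a(U^\perp\otimes M^*)\otimes A\ \cong\ \Lambda^b(Q\otimes M)\otimes A(-t)\otimes(\det M)^{k-N},\qquad b=t(N-k)-a .$$
Here $A$ is a sum of bundles $E_t^\mu\otimes S^\gamma(0)$ with $\|\gamma\|\le k-t$. The weight $\gamma=0$ occurs once if $\beta=\beta'$, and does not occur otherwise.

By (R1) and (R3), the bundle $\Lambda^b(Q\otimes M)\otimes E_t^\mu$ is built from bundles $\Sigma^\delta U$ with $|\delta|\le b+|\mu|$. The terms with equality form
$$\operatorname{Sym}^b(U\otimes M)\otimes\Sigma^{\mu^T}U=\bigoplus_{|\nu|=b}\Sigma^\nu U\otimes\Sigma^{\mu^T}U\otimes\Sigma^\nu M .$$
By Lemma 3.2(b), the cohomology vanishes unless $b+|\mu|\ge t(h+1)$. Equivalently,
$$a\le|\mu|+t(t+\varepsilon).$$

When equality holds, only $\gamma=0$ and the rectangle contribute. The rectangle occurs in $\Sigma^\nu U\otimes\Sigma^{\mu^T}U$ only when $\nu$ is the complement of $\mu^T$ in it, and then it occurs once. For that $\nu$ we have $\Sigma^\nu M=\Sigma^{\mu^T}M^*\otimes(\det M)^{h+1}$.

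So the part of $C_0$ of degree $|\mu|+t(t+\varepsilon)$ is zero if $\beta\ne\beta'$. If $\beta=\beta'$, it is at most one copy of $\Sigma^{\mu^T}M\otimes(\det M)^{t+\varepsilon}$.

The top graded piece of $H$ lies in its socle. By Lemma 2.3, $H$ therefore vanishes in degrees greater than $|\mu|$. Its degree $|\mu|$ part is zero if $\beta\ne\beta'$, and is at most $\Sigma^{\mu^T}M$ if $\beta=\beta'$. By (3), whenever $|\mu'|\ge|\mu|$,
$$\operatorname{Hom}\big(B,\,F_t^{\mu'}\otimes S^{\beta'}(\tau)\big)=\begin{cases}\Bbbk&\text{if }(\mu',\beta')=(\mu,\beta),\\0&\text{otherwise.}\end{cases}$$
In the first case we use $B\ne0$, which follows from (R3) and $h\le N-k$.

This proves that the collection is strong and exceptional.

## 5. Fullness

For an isotropic subspace $W\subset V$ of dimension $t\le k$, put $X_W=\{U\in X:W\subset U\}$. This is the Grassmannian of isotropic $(k-t)$-planes in $W^\perp/W$. All restrictions below are derived.

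**Lemma 5.1.** *For $L\in D^b(X)$, the object $L\otimes\Lambda(Q\otimes\Bbbk^t)$ is acyclic if and only if $L(t)|_{X_W}$ is acyclic for every isotropic $W$ of dimension $t$.*

*Proof.* We may assume $t\ge1$. We have $\Lambda(Q\otimes\Bbbk^t)\cong\Lambda(U^\perp\otimes\Bbbk^t)(t)$. By (R2), the first condition says that $L(t)\otimes\Sigma^\alpha U^*$ is acyclic for all $\alpha$ with at most $t$ rows.

Let $\pi$ and $q$ be the projections from the variety of isotropic flags $W\subset U$ to $X$ and to the Grassmannian of isotropic $t$-planes. Then $R\pi_*\Sigma^\alpha W^*=\Sigma^\alpha U^*$. So the condition says that $Rq_*\pi^*(L(t))\otimes\Sigma^\alpha W^*$ is acyclic for all such $\alpha$.

Since $\det W^*$ is ample, this is equivalent to $Rq_*\pi^*(L(t))=0$. The fibres of the smooth map $q$ are the $X_W$, so base change finishes the proof. ∎

Fix $K\in D^b(X)$, and call a bundle $B$ *null* if $K\otimes B$ is acyclic. Assume that all members of the collection are null. Since an exceptional collection generates an admissible subcategory, fullness will follow once we prove $K=0$.

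Let $\mathsf N(t,p,\theta)$ be the statement
$$\Lambda(Q\otimes\Bbbk^t)\otimes\mathbb S_p(\theta)\ \text{ is null.}$$
Both $\mathcal O$ and $\mathcal O(1)$ are summands of $\Lambda Q$. Hence, whenever the indices are nonnegative,
$$\mathsf N(t,p,\theta)\ \Longrightarrow\ \mathsf N(t-1,p,\theta),\quad\mathsf N(t-1,p,\theta+1),\quad\mathsf N(t,p-2,\theta).\tag{5}$$

Let $r_0=1$ if $\varepsilon=1$, and $r_0=2$ if $\varepsilon=-1$. This is the smallest rank of a nonzero $\varepsilon$-symmetric form.

**Lemma 5.2.** *Let $\tau=t+\theta$ be a block index with $t=\lfloor\tau\rfloor\ge1$, and let $p=p(\tau)$. Assume $\mathsf N(t-1,p,\theta)$. If $t\ge r_0$, assume also $\mathsf N(t-r_0,\,p+r_0,\,\theta+r_0/2)$. Then $\mathsf N(t,p,\theta)$ holds.*

*Proof.* Take $\dim M=t$ and put
$$C=R\mathrm{pr}_{Z*}(K\otimes\mathbb S_p(\theta)\otimes\mathbb E).$$
Its derived fibre at $0$ is
$$C_0=\bigoplus_{\lambda\in Y_{N-k,t}}R\Gamma\big(K\otimes\mathbb S_p(\theta)\otimes\Sigma^\lambda Q\big)\otimes\Sigma^{\lambda^T}M,$$
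so it suffices to prove $C=0$.

The support of $C$ is closed and $\mathrm{GL}(M)$-stable. By Lemma 2.1 and the second assumption, it contains no form of rank $r_0$. Such forms lie in the closure of every nonzero orbit. Hence $C$ is supported at $0$.

The multiplicity space of $\Sigma^{\lambda^T}M$ in $H^\bullet(C)$ is $H^\bullet(K\otimes\mathbb S_p(\theta)\otimes E_t^\lambda)$. By (R3) and the first assumption, it vanishes if $\lambda_1<t$. So every highest weight of $\mathrm{GL}(M)$ occurring in $H^\bullet(C)$ has last coordinate at least $1$.

Suppose $C\ne0$. By Lemma 2.3, some $\Sigma^{\lambda^T}M$ with $\lambda^T_t\ge t+1+\varepsilon$ occurs in $C_0$. For this $\lambda$, the bundle $\Sigma^\lambda Q\otimes\mathbb S_p(\theta)$ is not null.

This bundle equals $\Sigma^\mu U^\perp\otimes\mathbb S_p(\tau)$, where $\mu$ is the complement of $\lambda$ in the $(N-k)\times t$ rectangle. The partition $\mu$ has $N-k-\lambda^T_t\le h(t)$ rows. By (R3) and induction on $|\mu|$, the bundle lies in the category generated by $\mathcal B_\tau$. So it is null, a contradiction. ∎

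**Lemma 5.3.** *Let $p\ge2$ be even and $t=k-p\ge0$. Assume $\mathsf N(t,p,0)$ and $\mathsf N(t+1,p-2,0)$. If $\varepsilon=1$, assume also $\mathsf N(t,p-1,\frac12)$. Then $\mathsf N(t,p,1)$ holds.*

*Proof.* Fix an isotropic $W$ of dimension $t$. Put $Y=X_W$ and $V'=W^\perp/W$. Let $U'$ and $Q'$ be the tautological bundles of $Y$, so that $U'$ has rank $p$ and $Q|_Y\cong Q'\oplus\mathcal O^t$. Each $\mathbb S_q(\theta)$ restricts to the bundle of the same name on $Y$.

Call a bundle on $Y$ null if its tensor product with $K(t)|_Y$ is acyclic. By Lemma 5.1, the following bundles are null on $Y$:
$$\mathbb S_p(0),\qquad\Lambda Q'\otimes\mathbb S_{p-2}(0),\qquad\mathbb S_{p-1}(\tfrac12)\ \ (\text{if }\varepsilon=1).$$
By the same lemma, it suffices to prove that $\mathbb S_p(1)$ is null on $Y$.

Let $D$ be a $p$-dimensional space with a nondegenerate $\varepsilon$-symmetric form $\sigma$, and let $\mathrm{Cl}=\mathrm{Cl}(V'\otimes D)$. Let $\mathbb P\cong\mathbb P^{p-1}$ parametrize hyperplanes $H\subset D$, so that $D/H=\mathcal O_{\mathbb P}(1)$. On $Y\times\mathbb P$ consider the bundle
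$$\mathcal G=\big(\mathrm{Cl}/\mathrm{Cl}\cdot(U'\otimes H)\big)\otimes\mathcal O_Y(1-p/2).$$

For fixed $H$, the algebra $\mathrm{Cl}$ is a free right module over $\mathrm{Cl}(V'\otimes H)$. So $\mathcal G|_{Y\times\{H\}}$ is a sum of copies of $\mathbb E_{\sigma|_H}(1-p/2)$.

The form $\sigma|_H$ has rank $p-2$ or, only if $\varepsilon=1$, rank $p-1$. By Lemma 2.1 and the list above, $\mathcal G|_{Y\times\{H\}}$ is null in both cases. Therefore
$$R\Gamma\big(Y\times\mathbb P,\ K(t)|_Y\otimes\mathcal G\otimes\mathcal O_{\mathbb P}(-p)\big)=0 .$$

On the other hand, $\mathrm{Cl}\otimes\mathcal O_Y$ is locally free as a right module over $\Lambda(U'\otimes D)$. So $\mathcal G$ has a filtration with quotients
$$\big(\mathbb E_\sigma(1-p/2)\otimes\Lambda^iU'\big)\boxtimes\mathcal O_{\mathbb P}(i),\qquad0\le i\le p .$$
The line bundle $\mathcal O_{\mathbb P}(i-p)$ is acyclic for $0<i<p$. It has one-dimensional cohomology for $i=0$ and $i=p$.

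It follows that $\mathbb E_\sigma(1-p/2)$ is null if and only if $\mathbb E_\sigma(-p/2)$ is null. By Lemma 2.1, these two bundles have the same summands as $\mathbb S_p(1)$ and $\mathbb S_p(0)$, respectively. ∎

**End of the proof of Theorem 2.2.** We prove $\mathsf N(t,p(\tau),\theta)$, where $\tau=t+\theta$ and $t=\lfloor\tau\rfloor$, by induction on $\tau$. For $t=0$ it says that the members of $\mathcal B_\tau$ are null.

Let $t\ge1$ and $p=p(\tau)$. By induction and (5), we know $\mathsf N(t_1,p_1,\theta_1)$ whenever it is defined and
$$\theta_1\in\{0,\tfrac12\},\qquad t_1+\theta_1<\tau,\qquad t_1+p_1\le k .\tag{6}$$
This gives the first hypothesis of Lemma 5.2. If $\varepsilon=1$ and $\theta=0$, it also gives the second, which is $\mathsf N(t-1,p+1,\frac12)$.

In the remaining cases with $t\ge r_0$, the second hypothesis is $\mathsf N(t_1,p_1,1)$ with $t_1=t-r_0$ and $p_1=p+r_0$. Here $p_1\ge2$ is even, $t_1+1<\tau$, and $t_1+p_1\le k$.

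* If $t_1+p_1<k$, then $\mathsf N(t_1+1,p_1,0)$ holds by (6), and (5) gives $\mathsf N(t_1,p_1,1)$.
* If $t_1+p_1=k$, then all hypotheses of Lemma 5.3 hold by (6), and that lemma gives $\mathsf N(t_1,p_1,1)$.

Lemma 5.2 completes the induction step.

For $\tau=k$ we obtain $\mathsf N(k,0,0)$. By Lemma 5.1 with $t=k$, the derived restriction of $K$ to every point of $X$ vanishes. Hence $K=0$. ∎

## 6. Proof of Theorem A

Suppose first that $P$ is maximal. Then $G/P$ is an ordinary Grassmannian, covered by [Ka], or one of the varieties of Theorem 2.2. For a spinor variety, the bundles are also $\mathrm{Spin}(2n)$-equivariant, because exceptional bundles are equivariant under simply connected semisimple groups [Po, Lemma 2.2].

In general we use the standard fibration argument and induction on dimension. Choose a maximal parabolic $P'\supset P$ and let $\pi:G/P\to G/P'$ be the projection. The fibre $P'/P$ is a flag variety of the derived group $L$ of a Levi subgroup of $P'$. This group is simply connected and classical. So the fibre has a full strong exceptional collection of $L$-equivariant bundles $F_j$.

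Let $T_0$ be the connected centre of the Levi subgroup. The finite group $T_0\cap L$ acts on the simple bundle $F_j$ by a character, which extends to $T_0$. Letting the unipotent radical act trivially makes $F_j$ equivariant under $P'$. So $F_j$ extends to a $G$-equivariant bundle $\mathcal F_j$ on $G/P$.

By base change, $R\pi_*(\mathcal F_j^*\otimes\mathcal F_{j'})$ is zero for $j>j'$, is $\mathcal O$ for $j=j'$, and is a vector bundle in degree $0$ for $j<j'$.

Let $(E_i)$ be the collection on $G/P'$, and let $\mathcal L$ be an ample line bundle there. By Serre vanishing, for $a\gg0$ the bundles
$$\mathcal F_j\otimes\pi^*(E_i\otimes\mathcal L^{aj}),$$
ordered first by $j$ and then by $i$, form a strong exceptional collection.

If $K$ is right orthogonal to all of them, then $R\pi_*(\mathcal F_j^*\otimes K)=0$ for all $j$. So $K$ vanishes on every fibre of $\pi$, and $K=0$. ∎

## 7. Proof of Theorem B

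Now the type of $G$ and the characteristic are arbitrary. Let $B\subset P$ be a Borel subgroup corresponding to the negative roots, as in [J]. Write $\mathcal L(M)$ for the bundle associated with a module $M$.

Write a weight as $\lambda=w\lambda^+$, with $\lambda^+$ dominant and $w$ of minimal length. Let $X_w\subset G/B$ be the Schubert variety and $\partial X_w$ its boundary. Define $B$-modules
$$\mathsf P(\lambda)=H^0(X_w,\mathcal L(\lambda^+)),\qquad\nabla(\lambda)=H^0(X_w,\mathcal L(\lambda^+)\otimes\mathcal I_{\partial X_w}),\qquad\Delta(\lambda)=\mathsf P(-\lambda)^* .$$
A module is *excellent* if it has a filtration by modules $\mathsf P(\lambda)$. We use three known results; see [vdK2] for an exposition.

**(B1)** (van der Kallen [vdK1].) Rational $B$-modules form a highest weight category with standard objects $\Delta(\lambda)$ and costandard objects $\nabla(\lambda)$. Its partial order satisfies $\mu<\lambda\Rightarrow|\mu|\le|\lambda|$, for a Weyl-invariant norm. In particular:

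* $\operatorname{Ext}_B^{>0}(\Delta(\lambda),\nabla(\mu))=0$ for all $\lambda,\mu$.
* $\operatorname{Ext}^1_B(\Delta(\mu),\Delta(\lambda))=0$ unless $\mu<\lambda$.
* A finite-dimensional module $M$ has a $\nabla$-filtration if $\operatorname{Ext}_B^1(\Delta(\mu),M)=0$ for all $\mu$.

**(B2)** (Mathieu [M].) The tensor product of an excellent module with a dominant character is excellent.

**(B3)** (Cohomology of Schubert varieties; see also [J, II.14].) Let $P'\supset B$ be a parabolic subgroup with Weyl group $W'$. Then $R\operatorname{ind}_B^{P'}\mathsf P(\lambda)$ is concentrated in degree $0$. It equals $\mathsf P(\lambda')$, where $\lambda'\in W'\lambda$ is antidominant for the Levi subgroup of $P'$.

The following consequence is also known; we recall its proof.

**Lemma 7.1.** *If $M$ is excellent and $M'$ has a $\nabla$-filtration, both being finite-dimensional, then $H^{>0}(G/B,\mathcal L(M\otimes M'))=0$.*

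*Proof.* The module $\mathsf P(\lambda)$ is obtained from the character $\lambda^+$ by successive inductions to minimal parabolic subgroups. Let $H$ be a dual Weyl module of $G$; it is excellent. By the tensor identity, $\mathsf P(\lambda)\otimes H$ is obtained in the same way from $\lambda^+\otimes H$. It is therefore excellent, by (B2) and (B3).

The module $\Bbbk[G]$ has an exhaustive filtration with dual Weyl quotients [J, II.4.20]. So (B1) gives
$$H^i(G/B,\mathcal L(M\otimes M'))=H^i(B,M\otimes\Bbbk[G]\otimes M')=0\qquad(i>0).\qquad∎$$

Let $\Lambda_P$ be the set of weights that are dominant for the Levi subgroup of $P$. By (B3), $\Delta(\lambda)$ is a $P$-module for $\lambda\in\Lambda_P$. For $P$-modules one has $\operatorname{Ext}_P^\bullet=\operatorname{Ext}_B^\bullet$ [J, II.4.7].

**Construction.** Fix $\lambda\in\Lambda_P$. List the finitely many $\mu\in\Lambda_P$ with $\mu<\lambda$ as $\mu_1,\dots,\mu_m$, in such a way that $\mu_i>\mu_j$ implies $i<j$. Starting with $T_0=\Delta(\lambda)$, form the universal extensions of $P$-modules
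$$0\to T_{i-1}\to T_i\to\Delta(\mu_i)\otimes\operatorname{Ext}^1_P(\Delta(\mu_i),T_{i-1})\to0 .$$
Put $T(\lambda)=T_m$.

Step $i$ kills $\operatorname{Ext}_P^1(\Delta(\mu_i),-)$, and by (B1) later steps do not create it again. For the other $\mu\in\Lambda_P$, the functor $\operatorname{Ext}^1_P(\Delta(\mu),-)$ vanishes on every layer. Thus
$$\operatorname{Ext}^1_P(\Delta(\mu),T(\lambda))=0\qquad\text{for all }\mu\in\Lambda_P .$$

Now let $\mu$ be any weight. By the tensor identity and (B3), there is $\mu'\in\Lambda_P$ with
$$\operatorname{Ext}^1_B(\Delta(\mu),T(\lambda))=H^1\big(P,\,R\operatorname{ind}_B^P(\mathsf P(-\mu))\otimes T(\lambda)\big)=\operatorname{Ext}^1_P(\Delta(\mu'),T(\lambda))=0 .$$
By (B1), $T(\lambda)$ has a $\nabla$-filtration. By construction, $T(\lambda)^*$ is excellent.

**Vanishing.** A globally generated line bundle on $G/P$ has the form $\mathcal L(\chi)$ for a dominant character $\chi$ of $P$. Pullback to $G/B$ preserves cohomology. So (B2) and Lemma 7.1 give
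$$\operatorname{Ext}^{>0}_{G/P}\big(\mathcal L(T(\lambda)),\ \mathcal L(T(\mu))\otimes\mathcal L(\chi)\big)=0\qquad(\lambda,\mu\in\Lambda_P).$$

**Generation.** Choose $\xi$ with $\mathcal L(\xi)$ very ample on $G/P$. Put $d=\dim G/P$ and
$$\mathcal T=\bigoplus_{\lambda\in\Lambda_P,\ |\lambda|\le d|\xi|}\mathcal L(T(\lambda)).$$
The index set is finite and downward closed in $\Lambda_P$. By induction along the order, the summands generate $\mathcal L(\Delta(\lambda))$ for every $\lambda$ in it.

In particular, they generate $\mathcal L(\Delta(-a\xi))=\mathcal L(\xi)^{-a}$ for $0\le a\le d$. These line bundles classically generate $D^b(G/P)$ by [O, Theorem 4]. This proves Theorem B. ∎
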